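\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CH}{\mathcal H}
\newcommand{\CE}{\mathcal E}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fS}{\mathfrak S}
\newcommand{\SF}{\mathsf F}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Scattering phase asymptotics]{Scattering phase asymptotics for many-particle Coulomb systems: the polarization and van der Waals laws}
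\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study collisions of two bound clusters, at least one of them neutral, for the $N$-particle Coulomb Schr\"odinger operator with statistics taken into account. At every non-exceptional energy we prove a Weyl formula for the phases of the multichannel scattering matrix. Its coefficient is given by the permanent multipoles, the polarizability or the van der Waals constant of the clusters. For spherical clusters we prove the O'Malley--Spruch--Rosenberg and Massey--Mohr formulas for the phase shifts $\delta_\ell(k)$, with relative error $O((k/\ell)^{1-\eps})$, uniformly down to the lowest threshold. For electron--atom and ion--atom collisions with finite scattering length $a$ we prove the modified effective range expansion
\[
\tan\delta_0(k)=-ak-\frac{\pi}{3}\beta^2k^2-\frac43\beta^2a\,k^3\log k+O(k^3),
\]
where $\beta^2$ is the polarizability of the atom in suitable units.
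\end{abstract}

\maketitle

\section{Introduction}

In atomic collision theory two distant clusters are usually replaced by point particles interacting through the potential $-C|x|^{-4}$ or $-C|x|^{-6}$. This leads to well-known formulas for the scattering phases. We derive these formulas from the many-particle Schr\"odinger equation.

\subsection{Background}
Take $N\ge3$ particles with charges $e_j\ne0$ and masses $m_j\in(0,\infty]$, at most one mass being infinite. Let
\[
H=-\sum_{j}\frac{1}{2m_j}\Delta_{x_j}+\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}
\]
on the space $X$ of configurations with centre of mass at the origin. Let $\fS$ be a group of permutations of identical particles, acting by real orthogonal matrices on a finite-dimensional spin space $\mathfrak s$. We consider $H$ on the subspace $\CH$ of $\fS$-invariant vectors of $L^2(X)\otimes\mathfrak s$, and denote by $\CP$ the projection onto $\CH$. This covers bosons and fermions, and allows one to fix the total spin and its projection.

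Let $\fa$ be a partition of the particles into two clusters $C_1,C_2$. Write points of $X$ as $(x,y)$, where $x\in\R^3$ joins the centres of mass of the clusters and $y$ collects the positions $y_j$ relative to these centres. Then
\[
H=-\frac1{2\mu}\Delta_x+h_\fa+I(x),\qquad I(x)=\sum_{i\in C_1,\,j\in C_2}\frac{e_ie_j}{|x+y_i-y_j|},
\]
where $\mu$ is the reduced mass. The internal Hamiltonian $h_\fa$ acts on $\mathfrak s$-valued functions of $y$ invariant under the subgroup $\fS_\fa\subset\fS$ that preserves each cluster.

Choose one partition in each $\fS$-orbit. By a \emph{channel} we mean a pair $\gamma=(\fa,E)$ such that at least one cluster is neutral, no element of $\fS$ interchanges the clusters, and $E$ is a discrete eigenvalue of $h_\fa$. (Identical atoms are included by labelling their nuclei.) Denote by $\CE$ the eigenspace, by $\Pi$ the projection onto it, and put $G=(h_\fa-E)^{-1}(1-\Pi)$. Let $H_0=-(2\mu)^{-1}\Delta_x+E$ on $L^2(\R^3;\CE)$ and $n_\fa=|\fS|/|\fS_\fa|$. The wave operators
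\[
\Omega^\pm_\gamma=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}\,n_\fa^{1/2}\CP\,e^{-itH_0}
\]
are isometric, and different channels give orthogonal ranges. The fibres of $(\Omega^+_{\gamma'})^*\Omega^-_\gamma$ are the blocks
\[
S_{\gamma'\gamma}(\lambda):L^2(\mathbb S^2;\CE_\gamma)\to L^2(\mathbb S^2;\CE_{\gamma'}),\qquad \lambda=E+\frac{k^2}{2\mu},\quad k>0,
\]
of the scattering matrix. We attach the index $\gamma$ to $E,k,\CE$, etc.\ only when several channels are involved. Let $\CT$ be the closed countable set of thresholds and eigenvalues of $H$ on $L^2(X)$. The blocks are continuous outside $\CT$, and \emph{we always assume that $\lambda\notin\CT$}.

Write the multipole expansion as $I(x)\sim\sum_{n\ge\nu}I_n(x)$. Here $I_n$ is harmonic and homogeneous of degree $-n$ in $x$, and is a homogeneous polynomial of degree $n-1$ in $y$. We have $\nu=2$ if one cluster has charge $q\neq0$, and $\nu=3$ if both are neutral. Define the following Hermitian matrices on $\CE$:
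\begin{equation}\label{eq:W}
W_n=\Pi I_n\Pi,\quad \nu\le n<2\nu;\qquad W_{2\nu}=\Pi I_{2\nu}\Pi-\Pi I_\nu GI_\nu\Pi .
\end{equation}
Let $\rho$ be the least $n$ with $W_n\not\equiv0$, and let $\rho=2\nu$ if there is none.

We call the channel \emph{simple} if $\CE$ is spanned by one normalized function $\varphi$. Then $\varphi$ is rotation invariant, so $\la\varphi,I_n(x)\varphi\ra$ is radial and harmonic, and hence vanishes for $n\ge2$. Thus
\[
\rho=2\nu,\qquad W_\rho(x)=-C_{2\nu}|x|^{-2\nu}.
\]
The number $C_6$ is the van der Waals constant, and $C_4=\alpha q^2/2$. Here $\alpha=2\la D\varphi,GD\varphi\ra$ is the static polarizability of the neutral cluster, $D$ being a component of its dipole moment. We put $\beta^2=\mu\alpha q^2$. In a simple channel $S_{\gamma\gamma}(\lambda)$ acts on spherical harmonics of degree $\ell$ as a number $e^{2i\delta_\ell(k)}$. The phase shift $\delta_\ell$ may be complex if other channels are open.

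The classical prediction is that for large $\ell$ or small $k$ the phase shift is close to
\begin{equation}\label{eq:born}
\delta^B_\ell(k)=
\begin{cases}
\dfrac{\pi\beta^2k^2}{(2\ell-1)(2\ell+1)(2\ell+3)},&\nu=2,\ \ell\ge1,\\[4mm]
\dfrac{6\pi\mu C_6k^4}{(2\ell-3)(2\ell-1)(2\ell+1)(2\ell+3)(2\ell+5)},&\nu=3,\ \ell\ge2.
\end{cases}
\end{equation}
The large-$\ell$ form of the second line goes back to Massey and Mohr \cite{MM}. The first line, together with the expansion \eqref{eq:mert} below, is the modified effective range theory of O'Malley, Spruch and Rosenberg. It was found for a one-particle potential in \cite{OSR}, and extended to composite targets by formal arguments in \cite{ORS}; see also \cite{CPS}.

On the rigorous side, Birman and Yafaev \cite{BY} obtained the asymptotics of the scattering phases for one particle in an asymptotically homogeneous potential. For many particles, the van der Waals law is known as a statement about energies at fixed positions of the nuclei, see \cite{MS,AS}. Electron--atom amplitudes were studied by Combes and Tip \cite{CT}, and the off-diagonal smoothness of two-cluster amplitudes by Skibsted \cite{Sk}. Closest to our subject are the papers of Jecko, Klein and Wang \cite{JKW}, who proved that ion--atom total cross-sections are finite, and of Skibsted and Wang \cite{SW}, who found the leading behaviour of the resolvent and of these cross-sections at a two-cluster threshold. To our knowledge, none of \eqref{eq:born}, \eqref{eq:mert} and the Birman--Yafaev formula has been established for a many-particle Coulomb system.

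\subsection{Main results}
For $\omega\in\mathbb S^2$ and $0\neq\eta\perp\omega$ introduce the matrix
\[
d_\gamma(\omega,\eta)=-\frac{\mu k^{\rho-2}}{2}\int_{\R}W_\rho(\eta+t\omega)\,dt,
\]
and the coefficients
\begin{equation}\label{eq:A}
A^\pm_\gamma=\frac1{8\pi^2}\int_{\mathbb S^2}\int_{|\eta|=1,\ \eta\perp\omega}\tr\big(d_\gamma(\omega,\eta)\big)_\pm^{2/(\rho-1)}\,d\eta\,d\omega .
\end{equation}
For a compact operator $K$ let $n(s,K)$ count its singular values above $s$. If $K=K^*$, let $n_\pm(s,K)$ count the eigenvalues of $\pm K$ above $s$.

\begin{thm}\label{thm:weyl}
Let $\mathcal C$ be a finite set of channels with $E_\gamma<\lambda$, and let $S=\{S_{\gamma'\gamma}(\lambda)\}_{\gamma',\gamma\in\mathcal C}$. Put $\rho_*=\min_{\mathcal C}\rho_\gamma$, $p=2/(\rho_*-1)$ and $A^\pm=\sum_{\gamma:\,\rho_\gamma=\rho_*}A_\gamma^\pm$. Then $S-1$ is compact and
\begin{equation}\label{eq:weyl}
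\lim_{s\to0}s^p\,n_\pm\Big(s,\frac{S-S^*}{4i}\Big)=A^\pm,\qquad
\lim_{s\to0}s^p\,n\Big(s,\frac{S-1}{2}\Big)=A^++A^-.
\end{equation}
Moreover, $A_\gamma^++A_\gamma^->0$ whenever $W_\rho\not\equiv0$. This is always so if $E=\inf\sigma(h_\fa)$.
\end{thm}

For the low-energy results we need the channel to be the lowest one:
\begin{equation}\label{eq:low}
\gamma\ \text{is simple},\qquad E=\inf\sigma(h_\fa)<\inf\sigma(h_\fb)
\end{equation}
for all two-cluster partitions $\fb$ outside the orbit of $\fa$. In this case $C_{2\nu}>0$.

\begin{thm}\label{thm:phase}
Let the channel be simple, and let $0<\eps\le1/2$. Then
\begin{equation}\label{eq:phase}
\delta_\ell(k)=\delta_\ell^B(k)+O\bigg(\frac{k^{2\nu-2}}{\ell^{2\nu-1}}\Big(\frac k\ell\Big)^{1-\eps}\bigg)\pmod\pi,\qquad \frac{\ell}{k}\to\infty,
\end{equation}
uniformly in each of the following ranges.
\begin{enumerate}
\item The energy $\lambda$ lies in a compact subset of $(E,\infty)\setminus\CT$.
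\item Condition \eqref{eq:low} holds, $0<k\le k_0$ with some $k_0>0$, and $\ell\ge\nu$. The value $\ell=\nu-1$ is also allowed if $H$ has no eigenfunction with eigenvalue $E$ and angular momentum $\nu-1$.
\end{enumerate}
\end{thm}

Let $r=(1+|\mathbf x|^2)^{1/2}$, $\mathbf x\in X$, where the norm is given by the mass metric. We say that $E$ is a \emph{resonance} if the equation $(H-E)\Psi=0$ has a rotation invariant solution with $r^{-5/4}\Psi\in\CH$ and $\Psi\notin\CH$. This is the case of infinite scattering length.

\begin{thm}\label{thm:mert}
Suppose that $\nu=2$, that \eqref{eq:low} holds, and that $E$ is not a resonance. Then there is a number $a\in\R$ such that
\begin{equation}\label{eq:mert}
\tan\delta_0(k)=-ak-\frac\pi3\beta^2k^2-\frac43\beta^2a\,k^3\log k+O(k^3),\qquad k\to0.
\end{equation}
\end{thm}

\begin{remark}
\begin{enumerate}
\item If $\mathcal C$ exhausts the open channels, then $S$ is unitary by asymptotic completeness \cite{D}. Its eigenvalues $e^{2i\theta_n^\pm}$ in the upper and lower half-planes then satisfy $\pm n^{1/p}\theta_n^\pm\to(A^\pm)^{1/p}$. An example is electron scattering by a neutral atom below the ionization energy.
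\item Consider an electron and a neutral atom with a fixed nucleus, whose ground level is a single $S$-term, as for hydrogen or helium. Fix the total spin and its projection at values compatible with this term. Then \eqref{eq:low} follows from Zhislin's theorem.
\item The static polarizability governs \eqref{eq:phase} even when excitation, exchange and ionization channels are open.
\item Assume the conditions of Theorem \ref{thm:mert}, and that $E$ is not an eigenvalue with $\ell=1$. Since \eqref{eq:phase} is uniform, the waves $\ell\ge1$ contribute $O(k^2)$ to the elastic cross-section. Hence this cross-section equals
\[
4\pi\Big(a^2+\frac{2\pi}3\beta^2a\,k+\frac83\beta^2a^2k^2\log k\Big)+O(k^2).
\]
\item The threshold conditions for $\ell=0$ and $\ell=\nu-1$ are already needed in potential scattering. We do not verify them for particular atoms.
\end{enumerate}
\end{remark}

\subsection{Outline of the proof}
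The high phases are determined by the forward singularity of the scattering amplitude. We isolate its leading homogeneous part and show that the rest is smoother.

\textit{Step 1: polarization.} In the usual stationary formula for $S$ the induced interaction is hidden in the term containing the full resolvent. We move it into the explicit term by adding to $\varphi$ its first-order deformation in the field of the other cluster. This is the polarized orbital of atomic physics \cite{T,CPS}. The corresponding effective potential also appears in \cite{JKW}.

\textit{Step 2: the resolvent term.} After this change the resolvent term is of lower order, provided that we have a weighted bound for the resolvent. At a fixed energy the bound is known. Near the threshold we prove a version with $k$-dependent weights that respects the statistics.

\textit{Step 3: asymptotics.} The explicit term is a pseudodifferential operator on the sphere, and the Birman--Solomyak formula applies to it. For $\ell=0$ we compare $H$ with a one-particle operator having the same scattering length, in the spirit of Kohn's variational principle \cite{K}.

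\subsection{Plan of the paper}
Step 1 is carried out in Section \ref{sect:J}, and the threshold estimates in Section \ref{sect:res}. Sections \ref{sect:weyl}--\ref{sect:mert} prove the three theorems. The Appendix treats the one-particle radial equation.

\subsection{Notational conventions}
\textit{Weights.} On $\R^3$ we set $r(x)=r(x,0)$. On both $X$ and $\R^3$ we write $\|f\|_\sigma=\|r^\sigma f\|$ and $\|f\|_{1,\sigma}=\|f\|_\sigma+\|\nabla f\|_\sigma$. A function $w=w(r)>0$ is \emph{admissible} if $|w^{(j)}|\lesssim r^{-j}w$ for $j=1,2$. For such $w$, with some $m$,
\begin{equation}\label{eq:temp}
\Big(\frac{w(x,y)}{w(x,0)}\Big)^{\pm1}\lesssim\la y\ra^m,\qquad |w(x,y)-w(x,0)|\lesssim\la y\ra^m\,r^{-1}w(x,y).
\end{equation}

\textit{Bounds.} The constants implied by $\lesssim$ are independent of $k$ and $\ell$ in the ranges considered. They depend on a weight only through its admissibility constants. Since the Coulomb potential is infinitesimally bounded by the Laplacian,
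\[
\|w\nabla\Psi\|+\|w\nabla^2\Psi\|\lesssim\|w\Psi\|+\|wH\Psi\| .
\]
We use this without further comment.

\textit{Operators.} We write $R(z)=(H-z)^{-1}$ and $R_0(z)=(H_0-z)^{-1}$. The cut-off $\chi\in C^\infty(\R^3)$ is real and radial, with $\chi=0$ for $|x|\le1$ and $\chi=1$ for $|x|\ge2$.

\section{The polarized identification}\label{sect:J}

\subsection{Definition and estimates}
Let $\mathcal D$ be the space of $\fS_\fa$-invariant functions $f(y)$ such that $\la y\ra^mf\in H^2$ for all $m$. By the Combes--Thomas estimates \cite{CTh}, $\CE\subset\mathcal D$ and $G\mathcal D\subset\mathcal D$. For a family $K(x)$ of operators defined on $\CE$, the notation $K=O(|x|^{-n})$ will mean that $\|\la y\ra^mK(x)\|\lesssim|x|^{-n}$ for $|x|\ge1$ and every $m$.

Put $\tilde I=\sum_{n=\nu}^{2\nu+1}I_n$. For $f\in\mathcal D$ and all $m$,
\begin{equation}\label{eq:multi}
\|\la y\ra^m(I(x)-\tilde I(x))f\|\lesssim|x|^{-2\nu-2},\qquad|x|\ge1.
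\end{equation}
Indeed, in the region $|y|\le c|x|$ this is Taylor's formula. In its complement it follows from Hardy's inequality and the decay of $f$. Define
\[
Q(x)=-G\tilde I(x)|_\CE,\qquad J^0f=\chi(1+Q)f,\qquad J=n_\fa^{1/2}\CP J^0,\qquad T=HJ-JH_0 .
\]
By \eqref{eq:temp}, $J$ and $J^*$ are bounded in $L^2$ with any admissible weight.

\begin{lem}\label{lem:J}
For every admissible $w$,
\begin{align}
\|wTf\|&\lesssim\|wr^{-\nu-1}\nabla f\|+\|wr^{-\min(\rho,\nu+2)}f\|,\label{eq:T}\\
\|w(J^*T-\chi^2W_\rho)f\|&\lesssim\|wr^{-2\nu-1}\nabla f\|+\|wr^{-\rho-1}f\|,\label{eq:JT}\\
\|w(J^*J-1)f\|&\lesssim\|wr^{-2\nu}f\|.\label{eq:JJ}
\end{align}
For a simple channel one can replace $r^{-\rho-1}$ in \eqref{eq:JT} by $r^{-2\nu-2}$, and
\begin{equation}\label{eq:Tstar}
\|T^*\Psi\|_\sigma\lesssim\|\Psi\|_{1,\sigma-3},\qquad\sigma\in\R.
\end{equation}
If $\gamma'\ne\gamma$, then $J_{\gamma'}^*T_\gamma=L+L'$, where $\|L'f\|_\sigma\lesssim\|f\|_{1,\sigma-2\nu_\gamma-2}$. Here $L=0$ if the partitions differ. Otherwise $L$ is a first order differential operator whose coefficients are finite sums of smooth homogeneous functions multiplied by $\chi^2$.
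\end{lem}

\begin{proof}
We have $T=n_\fa^{1/2}\CP T^0$, where $T^0=HJ^0-J^0H_0=B_1(x)\cdot\nabla+B_0(x)$. Both coefficients are bounded and vanish for $|x|\le1$. Since $(h_\fa-E)Q=-(1-\Pi)\tilde I$, for $|x|\ge2$ they are
\[
B_1=-\frac1\mu\nabla Q,\qquad B_0=\Pi\tilde I+\tilde IQ-\frac1{2\mu}\Delta Q+(I-\tilde I)(1+Q).
\]
Here $\nabla^jQ=O(|x|^{-\nu-j})$ and $\Pi\tilde I\Pi=O(|x|^{-\rho})$. Together with \eqref{eq:multi} and \eqref{eq:temp} this gives \eqref{eq:T} and \eqref{eq:Tstar}.

As $\Pi Q=0$ and $3\nu\ge2\nu+2$, we also have $(1+Q)^*(1+Q)=1+O(|x|^{-2\nu})$ and
\[
(1+Q)^*B_1=O(|x|^{-2\nu-1}),\qquad (1+Q)^*B_0=\Pi(\tilde I-\tilde IG\tilde I)\Pi+O(|x|^{-2\nu-2}).
\]
The matrix on the right equals $W_\rho+O(|x|^{-\rho-1})$. In a simple channel $\varphi$ has a definite parity in $y$, so $\la I_\nu\varphi,GI_{\nu+1}\varphi\ra=0$, and there is no term of degree $-2\nu-1$. This proves \eqref{eq:JT}, its refinement and \eqref{eq:JJ} for $J^0,T^0$ in place of $J,T$. For two channels with the same partition, the formulas for $B_0,B_1$ give the required decomposition of $J^{0*}_{\gamma'}T^0_\gamma$.

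It remains to account for exchange. Write $\CP=|\fS|^{-1}\sum_gU_g$, and let $\fa,\fa'$ be the partitions of $\gamma,\gamma'$. The terms of $J_{\gamma'}^*T_\gamma$ with $g\fa=\fa'$ occur only if $\fa=\fa'$, and they add up to $J_{\gamma'}^{0*}T_\gamma^0$. If $g\fa\ne\fa'$, then the internal coordinates $y',y''$ of $\fa'$ and $g\fa$ determine the point of $X$, so that $r\lesssim\la y'\ra\la y''\ra$. Consequently,
\[
\|J^{0*}_{\gamma'}U_gT^0_\gamma f\|_m\lesssim\|f\|_{1,-m},\qquad \|J^{0*}_{\gamma'}U_gJ^0_\gamma f\|_m\lesssim\|f\|_{-m}
\]
for every $m$. Such terms do not affect any of the bounds.
\end{proof}

\subsection{The stationary representation}
Define
\[
(\SF f)(\omega)=(\mu k)^{1/2}(2\pi)^{-3/2}\int e^{-ik\omega\cdot x}f(x)\,dx,\qquad\omega\in\mathbb S^2 .
\]
Since $\chi(1+Q)\to1$ as $|x|\to\infty$, the wave operators do not change if $n_\fa^{1/2}\CP$ is replaced by $J$. By \eqref{eq:T}, $\|Tf\|_1\lesssim\|f\|_{1,-1}$. Thus we can use the limiting absorption principle of \cite{PSS} and the stationary formula of smooth scattering theory with an identification, see \cite[Ch.~5]{Y1}. They read as follows.

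\begin{prop}\label{prop:stat}
For $\sigma>1/2$ the norm limit $r^{-\sigma}R(\lambda+i0)r^{-\sigma}$ exists and is continuous in $\lambda\notin\CT$. Moreover,
\begin{equation}\label{eq:stat}
S_{\gamma'\gamma}(\lambda)=\delta_{\gamma'\gamma}-2\pi i\,\SF_{\gamma'}\big(J_{\gamma'}^*T_\gamma-T_{\gamma'}^*R(\lambda+i0)T_\gamma\big)\SF_\gamma^* .
\end{equation}
\end{prop}

\section{Resolvent estimates at the threshold}\label{sect:res}

In this section we assume \eqref{eq:low}, and all functions $\Psi,F$ on $X$ are $\fS$-invariant. Threshold solutions and resolvent asymptotics are studied in \cite{SW} by Grushin's method, in much greater generality. We give a direct proof of the particular bound that we need.

\subsection{Reduction to the channel component}
The first lemma rests on the localization argument from the HVZ theorem, see \cite[Ch.~3]{CFKS}, and \cite{AS} for a similar use of it.

\begin{lem}\label{lem:coerc}
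Let $w$ be admissible and let $z\in\mathbb C$ be sufficiently close to $E$. Then
\begin{equation}\label{eq:coerc}
\|w\Psi\|\lesssim\|w(H-z)\Psi\|+\|wJ^*\Psi\|+\|wr^{-1}\Psi\|
\end{equation}
for all $\Psi\in H^2_{\rm loc}$ for which the right-hand side is finite.
\end{lem}

\begin{proof}
Take an $\fS$-equivariant Ruelle--Simon partition $j_0^2+\sum_\fb j_\fb^2=1$, where $\fb$ runs over all two-cluster partitions. Thus $j_0$ has compact support, $|\nabla j_\fb|\lesssim r^{-1}$, and the interaction between the clusters of $\fb$ is $O(r^{-1})$ on the support of $j_\fb$. For $f\in\CH\cap H^1$ the IMS formula gives
\[
\la f,(H-E)f\ra\ge\sum_\fb\la j_\fb f,(h_\fb-E)j_\fb f\ra-C\|f\|_{-1/2}^2 .
\]
The function $j_\fb f$ is $\fS_\fb$-invariant. By \eqref{eq:low}, there is a $c>0$ such that $h_\fb-E\ge c$ outside the orbit of $\fa$, and $h_\fa-E\ge c(1-\Pi)$. Hence the sum is at least $c\|f\|^2-cn_\fa\|\Pi j_\fa f\|^2$.

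Since $|j_\fa(x,y)-j_\fa(x,0)|\lesssim\la y\ra^2r^{-1}$ and $J^*f=n_\fa^{1/2}\chi(\Pi+Q^*)f$, we have
\[
\|\Pi j_\fa f\|\lesssim\|\Pi f\|+\|f\|_{-1}\lesssim\|J^*f\|+\|f\|_{-1}.
\]
Using $\|f\|^2_{-1/2}\le\|f\|\|f\|_{-1}$, we obtain for $|z-E|\le c/2$ that
\[
\|f\|^2\lesssim\la f,(H-\re z)f\ra+C\|J^*f\|^2+C\|f\|_{-1}^2 .
\]
Put $f=w\Psi$. The first term on the right equals $\re\la w^2\Psi,(H-z)\Psi\ra+O(\|wr^{-1}\Psi\|^2)$. By \eqref{eq:temp}, $\|J^*w\Psi-wJ^*\Psi\|\lesssim\|wr^{-1}\Psi\|$. This proves \eqref{eq:coerc} if $w\Psi\in L^2$. In general, apply it to the uniformly admissible weights $w/(1+\kappa r)$ and let $\kappa\downarrow0$.
\end{proof}

\subsection{Solutions at the threshold energy}
The equation $(H-z)\Psi=F$ implies that
\begin{equation}\label{eq:chan}
(H_0-z)J^*\Psi=J^*F-T^*\Psi .
\end{equation}

\begin{lem}\label{lem:decay}
Let $\Psi$ have angular momentum $\ell$, and let $\|\Psi\|_{-5/4}<\infty$ and $(H-E)\Psi=F$.
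\begin{enumerate}
\item If $\ell\ge1$ and $F=0$, then $\|\Psi\|_\sigma<\infty$ for all $\sigma<\ell-1/2$.
\item Let $\ell=0$ and $\|F\|_{7/4}+\|J^*F\|_{15/4}<\infty$. Then there is a unique number $c(\Psi)$ such that $\|J^*\Psi-c(\Psi)\chi|x|^{-1}\|_{-1/4}<\infty$. If $c(\Psi)=0$, then $\|\Psi\|_{7/4}<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
As $J$ commutes with rotations, we may assume that $J^*\Psi=t^{-1}v(t)Y_\ell$, where $t=|x|$ and $Y_\ell$ is a spherical harmonic. Suppose that $\|\Psi\|_\sigma<\infty$ with $\sigma\ge-5/4$, $\sigma\notin\mathbb Z+1/2$, and with $\sigma\le3/4$ in case (2). By \eqref{eq:chan} and \eqref{eq:Tstar},
\[
t^{\sigma+3}\big(v''-\ell(\ell+1)t^{-2}v\big)\in L^2(1,\infty).
\]
Solving this Euler equation and using Hardy's inequality, we find
\[
v=c_+t^{\ell+1}+c_-t^{-\ell}+v_1,\qquad t^{\sigma+1}v_1\in L^2(1,\infty).
\]
Here $c_+=0$, because $\|J^*\Psi\|_{-5/4}<\infty$. Lemma \ref{lem:coerc} now shows that $\|\Psi\|_{\sigma'}<\infty$ for $\sigma'\le\sigma+1$, provided that $\sigma'<\ell-1/2$ or $c_-=0$. Iteration gives (1).

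In case (2) the first step defines $c(\Psi)$. If this number vanishes, then $c_-=0$ at every step, and $\sigma$ takes successively the values $-1/4$, $3/4$, $7/4$.
\end{proof}

Denote by $\CN$ the space of solutions of $(H-E)\Psi=0$ with $\|\Psi\|_{-5/4}<\infty$. Call $\ell$ \emph{regular} if $\|\Psi\|_{5/4}<\infty$ for all $\Psi\in\CN$ of angular momentum $\ell$. By Lemma \ref{lem:decay}, every $\ell\ge2$ is regular. The value $\ell=1$ is regular if $E$ is not an eigenvalue in that sector, and $\ell=0$ is regular if $E$ is not a resonance.

\subsection{A uniform bound}
Let $P$ be the orthogonal projection onto $\ker(H-E)\subset\CH$. For $0<\eps\le1/2$ introduce the uniformly admissible weights
\[
w_k=r^{(1+\eps)/2}\,(k+r^{-1})^{-1/2}.
\]
For bounded $k$ they satisfy $r^{1/2}\lesssim w_k\le r^{5/4}$.

\begin{thm}\label{thm:lap}
The space $\CN$ is finite-dimensional. There is a $k_0>0$ such that
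\begin{equation}\label{eq:lap}
\|w_k^{-1}R(z)(1-P)F\|\lesssim\|w_kF\|,\qquad\im z>0,\quad k=(2\mu|z-E|)^{1/2}\le k_0,
\end{equation}
for all $F$ containing only regular angular momenta.
\end{thm}

\begin{proof}
Let $s=(1+\eps)/2$. The free resolvent satisfies the standard bounds
\[
\|r^{-s}R_0(z)r^{-s}\|\lesssim k^{-1},\qquad\|r^{-s}R_0(z)r^{-s-1}\|+\|r^{-s-1/2}R_0(z)r^{-s-1/2}\|\lesssim1,
\]
see \cite{PV} and \cite{JK}. By interpolation, $\|r^{-s}R_0(z)r^{-s-1/2}\|\lesssim k^{-1/2}$. Since $w_k^{-1}\le k^{1/2}r^{-s}+r^{-s-1/2}$, it follows that $\|w_k^{-1}R_0(z)w_k^{-1}\|\lesssim1$.

For $\Psi=R(z)F$, formulas \eqref{eq:chan} and \eqref{eq:Tstar} now give $\|w_k^{-1}J^*\Psi\|\lesssim\|w_kF\|+\|\Psi\|_{1,-7/4}$. By Lemma \ref{lem:coerc},
\begin{equation}\label{eq:apriori}
\|w_k^{-1}\Psi\|\lesssim\|w_kF\|+\|\Psi\|_{1,-3/2}.
\end{equation}
The same argument applies to $\Psi\in\CN$, with $F=0$, $k=0$ and $\eps=1/2$, because a harmonic function $g$ on $\R^3$ with $\|g\|_{-5/4}<\infty$ vanishes. By Rellich's theorem, a set on which $\|\Psi\|_{-5/4}+\|H\Psi\|_{-5/4}$ is bounded is precompact in the norm $\|\cdot\|_{1,-3/2}$. Hence $\dim\CN<\infty$.

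On the regular sectors we thus have $\|w_kPF\|\lesssim\|w_kF\|$, so it suffices to prove \eqref{eq:lap} when $PF=0$. If it fails for every $k_0$, there are $z_n\to E$ and $\Psi_n=R(z_n)F_n$ in the regular sectors with
\[
P\Psi_n=0,\qquad\|w_{k_n}^{-1}\Psi_n\|=1,\qquad\|w_{k_n}F_n\|\to0 .
\]
A subsequence converges to some $\Psi\in\CN$, weakly for $\|\cdot\|_{-5/4}$ and strongly for $\|\cdot\|_{1,-3/2}$. By \eqref{eq:apriori}, $\Psi\ne0$. By regularity $\|\Psi\|_{5/4}<\infty$, so $\Psi=P\Psi$ and $\|\Psi\|^2=\lim\la\Psi,\Psi_n\ra=0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:weyl}}\label{sect:weyl}

\subsection{Operators on the sphere}
Write $K\in\mathbf O_m$ if the singular values of $K$ are $O(n^{-m/2})$. These classes are linear, and $\mathbf O_m\mathbf O_{m'}\subset\mathbf O_{m+m'}$. By the trace theorem, $\SF r^{-\sigma}$ maps $L^2(\R^3)$ into $H^{\sigma-1/2}(\mathbb S^2)$ for $\sigma>1/2$. Since $\nabla\SF^*=\SF^*ik\omega$, we get
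\begin{equation}\label{eq:trace}
r^{-\sigma}\SF^*,\ r^{-\sigma}\nabla\SF^*\in\mathbf O_{\sigma-1/2},\qquad\sigma>1/2 .
\end{equation}
The first part of the next proposition is the calculation of Birman and Yafaev \cite{BY} (see also \cite[Ch.~8]{Y2}), applied to each entry of $W_\rho$. The second part is the formula of Birman and Solomyak \cite{BS} for matrix symbols.

\begin{prop}\label{prop:BY}
The self-adjoint operator $\mathsf B_\gamma=-\pi\SF\chi^2W_\rho\SF^*$ is a classical pseudodifferential operator on $\mathbb S^2$ of order $1-\rho$, with principal symbol $d_\gamma(\omega,-\eta)$. Moreover,
\[
\lim_{s\to0}s^{2/(\rho-1)}n_\pm(s,\mathsf B_\gamma)=\frac1{(2\pi)^2}\int_{T^*\mathbb S^2}n_\pm\big(1,d_\gamma(\omega,\eta)\big)\,d\omega\,d\eta=A_\gamma^\pm .
\]
\end{prop}

\subsection{The asymptotics}
We claim that for $0<\eps<1$
\begin{equation}\label{eq:struct}
S-1-2i\bigoplus_{\gamma\in\mathcal C}\mathsf B_\gamma\in\mathbf O_{\rho_*-\eps}.
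\end{equation}
Consider the terms of \eqref{eq:stat} in turn.

By \eqref{eq:JT} and \eqref{eq:trace} with $\sigma=(\rho_\gamma+1)/2$, the operator $\SF_\gamma(J_\gamma^*T_\gamma-\chi^2W_{\rho_\gamma})\SF_\gamma^*$ belongs to $\mathbf O_{\rho_\gamma}\subset\mathbf O_{\rho_*}$.

For $\gamma'\ne\gamma$ use the decomposition $L+L'$ of Lemma \ref{lem:J}. The term $L'$ contributes an element of $\mathbf O_{2\nu_\gamma+1}\subset\mathbf O_{\rho_*}$. If $L\ne0$, then the partitions coincide, so $k_{\gamma'}\ne k_\gamma$. The kernel of $\SF_{\gamma'}L\SF_\gamma^*$ is built from the Fourier transforms of the coefficients of $L$ at the points $k_{\gamma'}\omega'-k_\gamma\omega\ne0$. These transforms are smooth away from the origin. Hence the kernel is smooth, and the operator lies in every $\mathbf O_m$.

Finally, the inequalities $2\le\rho_*\le\rho_\gamma\le2\nu_\gamma$ imply that $\min(\rho_\gamma,\nu_\gamma+1)\ge\rho_*/2+1$. By \eqref{eq:T} and \eqref{eq:trace},
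\[
r^{(1+\eps)/2}\,T_\gamma\SF_\gamma^*\in\mathbf O_{(\rho_*-\eps)/2}.
\]
By Proposition \ref{prop:stat}, all resolvent terms belong to $\mathbf O_{\rho_*-\eps}$. This proves \eqref{eq:struct}.

The operators $\mathsf B_\gamma$ with $\rho_\gamma>\rho_*$ also lie in $\mathbf O_{\rho_*-\eps}$. Elements of this class have singular values $o(n^{-1/p})$, so by the Ky Fan inequalities they do not change the limits in \eqref{eq:weyl}. Thus \eqref{eq:weyl} follows from Proposition \ref{prop:BY}.

\subsection{Positivity of the coefficient}
If $A_\gamma^++A_\gamma^-=0$, then $W_\rho$ has zero integral along every line avoiding the origin. On a plane avoiding the origin, $W_\rho$ is smooth and $O(|x|^{-2})$. The Radon transform is injective on $L^{3/2}(\R^2)$, and therefore $W_\rho\equiv0$.

Now let $E=\inf\sigma(h_\fa)$, so that $G$ is positive on $\CE^\perp$. The spherical mean of $\Pi I_{2\nu}\Pi$ is zero. Hence $W_{2\nu}\equiv0$ would force $\Pi I_\nu GI_\nu\Pi\equiv0$, that is, $I_\nu(x)\CE\subset\CE$. But $I_\nu(x)$ is the charge--dipole or the dipole--dipole interaction, a non-constant polynomial in $y$, and multiplication by it has no eigenvectors. Thus $W_{2\nu}\not\equiv0$, and so $W_\rho\not\equiv0$. \qed

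\section{Proof of Theorem \ref{thm:phase}}\label{sect:phase}

Let $Y_\ell$ be a normalized spherical harmonic of degree $\ell\ge\nu-1$. Put
\[
u=\SF^*Y_\ell=(2\mu k/\pi)^{1/2}\,i^\ell j_\ell(k|x|)\,Y_\ell ,
\]
where $j_\ell$ is the spherical Bessel function. By \eqref{eq:stat},
\begin{equation}\label{eq:Sl}
e^{2i\delta_\ell}=1-2\pi i\big(\la u,J^*Tu\ra-\la Tu,R(\lambda+i0)Tu\ra\big).
\end{equation}
The Weber--Schafheitlin integral \cite[\S13.41]{W} gives, for $1<\sigma<2\ell+3$,
\[
m(\sigma):=\int|x|^{-\sigma}|u|^2dx=\mu k^{\sigma-2}\,\frac{\Gamma(\sigma-1)\,\Gamma(\ell+\frac{3-\sigma}2)}{2^{\sigma-1}\Gamma(\frac\sigma2)^2\,\Gamma(\ell+\frac{1+\sigma}2)}\lesssim k^{\sigma-2}\ell^{1-\sigma}.
\]
In particular, $\delta_\ell^B=\pi C_{2\nu}m(2\nu)$. Denote $\mathsf e=k^{2\nu-1-\eps}\ell^{\eps-2\nu}$. This is the error in \eqref{eq:phase}, and $m(2\nu+1-\eps)\lesssim\mathsf e$.

We also need a bound for the gradient. Since $|\nabla u|^2=k^2|u|^2+\frac12\Delta|u|^2$, integration by parts gives
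\begin{equation}\label{eq:cacc}
\int w|\nabla u|^2dx\lesssim\int w\,(k+r^{-1})^2|u|^2dx
\end{equation}
for all admissible $w\lesssim r^{-2}$.

\textit{The explicit term.} Use \eqref{eq:JT}, \eqref{eq:cacc} and the bound $|1-\chi^2||x|^{-2\nu}\lesssim|x|^{-2\nu-1+\eps}$. They give
\[
\big|\la u,J^*Tu\ra+\pi^{-1}\delta_\ell^B\big|\lesssim\|u\|^2_{1,-\nu-1/2}+m(2\nu+1-\eps)\lesssim\mathsf e .
\]

\textit{The resolvent term.} By \eqref{eq:T} and \eqref{eq:cacc},
\[
\|w_kTu\|^2\lesssim\int w_k^2\,r^{-2\nu-2}(k+r^{-1})^2|u|^2dx\lesssim\int r^{-2\nu-1+\eps}|u|^2dx\lesssim\mathsf e .
\]
In range (1) the weight $w_k$ is comparable to $r^{(1+\eps)/2}$, so the resolvent term is $O(\mathsf e)$ by Proposition \ref{prop:stat}.

In range (2) the value $\ell$ is regular, and Theorem \ref{thm:lap} gives the same bound for the part containing $R(\lambda+i0)(1-P)$. Since $Tu=(H-\lambda)Ju$, the remaining part has modulus
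\[
(\lambda-E)^{-1}\|PTu\|^2=(\lambda-E)\|PJu\|^2 .
\]
It vanishes for all but finitely many $\ell$, and by assumption it vanishes for $\ell=\nu-1$. For $\ell\ge\nu$ the eigenfunctions have finite norm $\|\cdot\|_{\nu-(1+\eps)/2}$, by Lemma \ref{lem:decay}. For these finitely many $\ell$ we get
\[
(\lambda-E)\|PJu\|^2\lesssim k^2m(2\nu-1-\eps)\lesssim k^{2\nu-1-\eps}\lesssim\mathsf e .
\]

Altogether, $e^{2i\delta_\ell}=1+2i\delta_\ell^B+O(\mathsf e)$. As $(\delta_\ell^B)^2\lesssim\mathsf e$, taking the logarithm proves \eqref{eq:phase}. \qed

\section{Proof of Theorem \ref{thm:mert}}\label{sect:mert}

Choose $\varphi$ real and write $t=|x|$. All functions in this section are rotation invariant.

\subsection{The comparison operator}
Let $H_1=H_0+(2\mu)^{-1}U(t)$, where $U=-\beta^2t^{-4}$ for $t\ge1$. For $t<1$ the function $U$ is a real constant, to be chosen below. The operator
\[
T_1=HJ-JH_1=T-(2\mu)^{-1}JU
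\]
does not depend on this constant. Both $Ju$ and $T_1u$ depend only on the values of $u$ for $t>1$. Put $[u]_\sigma=\|u\|_\sigma+\|\nabla u\|_{\sigma+1}$, with the norms taken over $t>1$. By Lemma \ref{lem:J},
\begin{equation}\label{eq:T1}
\|T_1u\|_\sigma\lesssim[u]_{\sigma-4},\qquad\|J^*T_1u\|_\sigma\lesssim[u]_{\sigma-6}.
\end{equation}
For $t>1$ the equation $(H_1-E)u=0$ has the solutions $u^c=\cos(\beta/t)$ and $u^s=\beta^{-1}\sin(\beta/t)$. For both of them $[u]_{-7/4}<\infty$ and $(H-E)Ju=T_1u$.

\begin{lem}\label{lem:a}
There are a number $a\in\R$ and a function $\Theta$ with $\|\Theta\|_{7/4}<\infty$ such that
\[
(H-E)(Ju_0+\Theta)=0,\qquad u_0=u^c-au^s .
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:decay}(2), rotation invariant elements $\psi$ of $\ker(H-E)$ satisfy $\|\psi\|_{7/4}<\infty$. Hence $\la\psi,(H-E)Ju^c\ra=0$, that is, $PT_1u^c=0$. By Theorem \ref{thm:lap}, the functions $-R(z)T_1u^c$ have a weak limit point $\Theta'$ as $z\to E$. It satisfies $\|\Theta'\|_{-5/4}<\infty$ and $(H-E)\Theta'=-T_1u^c$. Passing to the real part, we may take $\Theta'$ real.

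In view of \eqref{eq:T1}, Lemma \ref{lem:decay}(2) applies to $\Theta'$ and to $Ju^s$. By \eqref{eq:JJ}, $c(Ju^s)=1$. Set $a=-c(\Theta')$ and $\Theta=\Theta'+aJu^s$. Then $c(\Theta)=0$, so $\|\Theta\|_{7/4}<\infty$. Also $Ju_0+\Theta=Ju^c+\Theta'$ solves the equation.
\end{proof}

Since $u_0=1-a/t+O(t^{-2})$, the number $a$ is the scattering length in the usual sense.

Now choose the constant value of $U$ so that $u_0$ extends to a solution of $(H_1-E)u_0=0$ regular at the origin. This is possible because the vectors $(\sin\kappa,\kappa\cos\kappa)$, $\kappa>0$, run through all directions in the plane. Let $u_k$ be the regular solution of $(H_1-\lambda)u_k=0$ with $u_k(0)=u_0(0)$, and let $\tilde\delta(k)$ be its phase shift. By Lemma \ref{lem:ode}, $\tan\tilde\delta$ has the expansion \eqref{eq:mert}, and \eqref{eq:ukbound} yields
\begin{equation}\label{eq:uk}
[u_k]_{-2}\lesssim1,\qquad[u_k-u_0]_{-4}\lesssim k^2,\qquad[u_k-u_0]_{-11/4}\lesssim k^{5/4}.
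\end{equation}

\subsection{Comparison of the phases}
It remains to show that $\delta_0=\tilde\delta+O(k^3)$ modulo $\pi$. By the chain rule for wave operators, $e^{2i\delta_0}$ is the product of $e^{2i\tilde\delta}$ and the scalar scattering matrix of the triple $(H,H_1,J)$ on radial functions. The stationary formula of Proposition \ref{prop:stat}, written for this triple, gives
\[
e^{2i\delta_0}=e^{2i\tilde\delta}\big(1-2\pi i\,\varkappa_kM(k)\big),\qquad M(k)=\la u_k,J^*T_1u_k\ra-\la T_1u_k,R(\lambda+i0)T_1u_k\ra .
\]
Here $\varkappa_k^{1/2}u_k$ has the same amplitude at infinity as $\SF^*Y_0$, so $\varkappa_k=O(k)$ by Lemma \ref{lem:ode}. Thus we must prove that $M(k)=O(k^2)$.

Since $T_1u_0=-(H-E)\Theta$, we can write
\[
T_1u_k=F-(H-\lambda)\Theta,\qquad F=T_1(u_k-u_0)-(\lambda-E)\Theta .
\]
By \eqref{eq:T1} and \eqref{eq:uk}, $\|F\|\lesssim k^2$ and $\|F\|_{5/4}\lesssim k^{5/4}$. The decay of $\Theta$ ensures that $R(\lambda+i0)(H-\lambda)\Theta=\Theta$. Therefore
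\begin{equation}\label{eq:M}
M(k)=\la u_k,J^*T_1u_k\ra-\la\Theta,(H-\lambda)\Theta\ra+2\re\la\Theta,F\ra-\la F,R(\lambda+i0)F\ra .
\end{equation}
The third term is $O(k^2)$. By Theorem \ref{thm:lap}, the fourth is bounded by a constant times $\|F\|_{5/4}^2+k^{-2}\|PF\|^2\lesssim k^2$. For the first term, \eqref{eq:T1} and \eqref{eq:uk} give
\[
|\la u_k,J^*T_1u_k\ra-\la u_0,J^*T_1u_0\ra|\lesssim[u_k-u_0]_{-4}\big([u_k]_{-2}+[u_0]_{-2}\big)\lesssim k^2 .
\]
Hence, up to $O(k^2)$, the right-hand side of \eqref{eq:M} equals
\[
\la Ju_0,T_1u_0\ra-\la\Theta,(H-E)\Theta\ra=-\la Ju_0+\Theta,(H-E)\Theta\ra .
\]
Since $\|Ju_0+\Theta\|_{-7/4}$ and $\|\Theta\|_{7/4}+\|H\Theta\|_{7/4}$ are finite, we may move $H-E$ to the left. The result is zero by Lemma \ref{lem:a}. This proves Theorem \ref{thm:mert}. \qed

\section{Appendix}

The expansion in the next lemma is due to O'Malley, Spruch and Rosenberg \cite{OSR}. We include a proof, since we also need the bounds \eqref{eq:ukbound}.

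\begin{lem}\label{lem:ode}
Let $U$, $u_k$ and $\tilde\delta$ be as in Section \ref{sect:mert}. Then for $t\ge1$ and $0\le k\le1$,
\begin{equation}\label{eq:ukbound}
|u_k|+t|u_k'|\lesssim1,\qquad|u_k-u_0|+t|u_k'-u_0'|\lesssim\min(1,k^2t^2).
\end{equation}
Moreover, $tu_k=A_1k^{-1}\sin kt+A_2\cos kt+o(1)$ as $t\to\infty$, where, as $k\to0$,
\[
A_1=1-\tfrac23\beta^2k^2\log k+O(k^2),\qquad A_2=-a-\tfrac\pi3\beta^2k-\tfrac23a\beta^2k^2\log k+O(k^2).
\]
In particular, $\tan\tilde\delta=kA_2/A_1$ equals the right-hand side of \eqref{eq:mert}.
\end{lem}

\begin{proof}
The function $v_k=tu_k$ satisfies
\begin{equation}\label{eq:volt}
v_k(t)=u_0(0)\frac{\sin kt}k+\int_0^t\frac{\sin k(t-t')}k\,U(t')v_k(t')\,dt' .
\end{equation}
As $\int t|U|\,dt<\infty$, Gronwall's lemma gives $|v_k|\lesssim t$ and $|v_k'|\lesssim1$.

Put $s_k=k^{-1}\sin kt-a\cos kt$ and $s_0=t-a$. Then $g=v_0-s_0=O((1+t)^{-1})$. Define $f$ by $v_k=s_k+g+f$. We have $f(0)=f'(0)=0$ and
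\[
f''+k^2f-Uf=U(s_k-s_0)-k^2g=O\big(k^2(1+t)^{-1}\big).
\]
By Gronwall's lemma again, $t^{-1}|f|+|f'|\lesssim k^2\log(2+t)$. This proves \eqref{eq:ukbound}.

By \eqref{eq:volt},
\[
A_1=u_0(0)+\int_0^\infty Uv_k\cos kt\,dt,\qquad A_2=-\int_0^\infty Uv_k\frac{\sin kt}k\,dt .
\]
At $k=0$ these expressions equal $1$ and $-a$. Subtract these values and substitute $v_k=s_k+g+f$. The interval $t<1$, the terms containing $g$ or $f$, and the term containing $a(\cos^2kt-1)$ all contribute $O(k^2)$. We are left with
\[
A_1=1-\beta^2K_1+O(k^2),\qquad A_2=-a+\beta^2(K_2-aK_1)+O(k^2),
\]
where
\begin{align*}
K_1&=\int_1^\infty\Big(\frac{\sin2kt}{2k}-t\Big)\frac{dt}{t^4}=\frac23k^2\log k+O(k^2),\\
K_2&=\int_1^\infty\Big(\frac{\sin^2kt}{k^2}-t^2\Big)\frac{dt}{t^4}=-\frac\pi3k+O(k^2).
\end{align*}
In the last line we used $\int_0^\infty(t^2-\sin^2t)\,t^{-4}dt=\pi/3$.
\end{proof}

\end{document}
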